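\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbK}{\mathbb{K}}
\newcommand{\bbL}{\mathbb{L}}
\newcommand{\gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\vol}{\operatorname{vol}}
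\newcommand{\gr}{\operatorname{gr}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\corr}[1]{\left\langle\!\left\langle #1\right\rangle\!\right\rangle}

\begin{document}

\title[Gromov--Witten theory and minimal models]{Gromov--Witten theory, orbifold minimal models\\ and the Kodaira dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

From dimension three on, the minimal model of a smooth projective variety is in general singular. When its singularities are finite quotients it has a cohomology ring and a Gromov--Witten theory of its own, constructed by Chen and Ruan \cite{CR} and, algebraically, by Abramovich, Graber and Vistoli \cite{AGV}. This paper shows that the genus zero Gromov--Witten invariants of \emph{any} smooth birational model remember that orbifold theory. In particular they remember the canonical volume and the numerical Kodaira dimension.

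\subsection{The question}
Two smooth complex projective varieties are \emph{symplectic deformation equivalent} if, after a diffeomorphism, their K\"ahler forms are joined by a path of symplectic forms. Do they then have the same Kodaira dimension?

For surfaces even the diffeomorphism type suffices \cite{FQ}, but for threefolds it does not \cite{Ra}. Koll\'ar \cite{Ko} and Ruan \cite{Ru} proved that uniruledness is invariant in every dimension. For varieties that are not uniruled the question is posed in \cite[Question 1.1]{Wu}. There Wu answers it for threefolds obtained from smooth minimal models by blowing up points, and for threefolds with even canonical class.

The difficulty is that the class $K_X$, which is a symplectic invariant, contains exceptional contributions, and its powers need not reflect the Kodaira dimension. A symplectic deformation need not respect the flips and contractions which remove these contributions.

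\subsection{The main theorem}
An \emph{orbifold} will mean a connected smooth proper Deligne--Mumford stack over $\CC$, of positive dimension, with trivial generic stabilizer and projective coarse moduli space.

\begin{definition}
An orbifold $\cY$ is \emph{minimal} if $K_\cY$ is nef and every twisted sector has age at least $1$. It is an \emph{orbifold minimal model} of a variety $X$ if moreover its coarse space is birational to $X$.
\end{definition}

By the Reid--Tai criterion \cite{Re} and \cite[Proposition 2.8]{Vi}, the coarse spaces of minimal orbifolds are the projective varieties with canonical quotient singularities and nef canonical class. They are not uniruled. If $\cY$ is an orbifold minimal model of a smooth projective $n$-fold $X$, then the canonical volume and the numerical Kodaira dimension of $X$ are
\[
\vol(X)=\int_\cY K_\cY^n,\qquad \nu(X)=\max\{j\mid K_\cY^j\neq0\text{ in }H^*(\cY,\QQ)\}.
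\]
If $K_\cY$ is semiample, as abundance predicts, then $\kappa(X)=\nu(X)$.

Call two smooth projective varieties \emph{related} if they are joined by a chain of smooth projective varieties in which neighbours are either birational or symplectic deformation equivalent. We write $H(\cY)$ for the part of the Chen--Ruan cohomology with complex coefficients that comes from the even cohomology of the inertia stack.

\begin{theorem}\label{Thm:main}
Let $X$ and $X'$ be related smooth projective varieties of any dimension, having orbifold minimal models $\cY$ and $\cY'$.
\begin{enumerate}
\item We have $\vol(X)=\vol(X')$ and $\nu(X)=\nu(X')$. So $X$ is of general type if and only if $X'$ is, and $\kappa(X)=\kappa(X')$ whenever $K_\cY$ and $K_{\cY'}$ are semiample.
\item The spaces $H(\cY)$ and $H(\cY')$, with their age gradings, are isomorphic.
\item If $K_\cY$ and $K_{\cY'}$ are ample and all twisted sectors have age greater than $1$, there is an isomorphism of graded rings $H(\cY)\simeq H(\cY')$ which preserves the canonical class and the class of a point.
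\end{enumerate}
\end{theorem}

Nothing is assumed about the intermediate members of the chain, or about the singularities met by a minimal model program for $X$ or $X'$.

The theorem falls short of a full answer to the question, since a minimal model can have terminal singularities which are not quotients. The invariant used in the proof is defined for every non-uniruled variety, but we do not compute it in that case.

\subsection{The principal block - manifold case}
If $X$ is not uniruled, multiplication by the point class has no quantum corrections. It therefore singles out one local factor of the quantum cohomology ring at the generic value of the parameters. This factor, with the corresponding summand of the quantum connection, will be called the \emph{principal block} $\fB(X)$.

It is one of the atoms of Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY}, who observed that a manifold with nef canonical class has a single atom. Its behaviour under blow-ups of manifolds is governed by Iritani's decomposition theorem \cite{I-blowup}, of which Cai \cite{Cai} has given a symplectic version. For surfaces, the relation between atoms and the Kodaira dimension is worked out in \cite[Section 3]{CHL}. These results do not reach a singular minimal model, which cannot be joined to $X$ by blow-ups of manifolds.

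\subsection{The principal block - orbifold case}
Most of the paper is devoted to the following statement, in which no minimality or crepancy is assumed.

\begin{theorem}\label{Thm:birational}
If the coarse spaces of two orbifolds $\cX$ and $\cX'$ are birational and not uniruled, then $\fB(\cX)$ and $\fB(\cX')$ are equivalent.
\end{theorem}

By destackification it is enough to treat a blow-up or a root construction $\widetilde\cX\to\cX$. We place $\widetilde\cX$ and $\cX$ at the two ends of a birational cobordism $\cW$, an orbifold with a $\gm$-action. The cobordism, its shift operator, and the use of localization and quantum Riemann--Roch at its ends are all taken from \cite{I-blowup}. See \cite{I-toric} and \cite{GYY} for related decompositions, for toric stacks and for simple variations of GIT quotients.

Where \cite{I-blowup} uses Fourier transforms, we use Galois theory. The equivariant quantum cohomology of $\cW$ surjects onto that of a general orbit closure $\PP^1$, where the relation
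\[
p(p-\lambda)=q
\]
holds. Its two roots belong to the two ends of $\cW$. Before the equivariant parameter $\lambda$ is inverted and the Novikov ring completed again, this equation is \emph{irreducible}. The principal blocks of $\widetilde\cX$ and $\cX$ are therefore two realizations of a single object defined over a quadratic extension. The argument never uses the quantum cohomology of the centre.

Section \ref{Sec:qc} defines the principal block. Sections \ref{Sec:cobordism} and \ref{Sec:ends} prove Theorem \ref{Thm:birational}. Section \ref{Sec:age} uses the age grading to deduce Theorem \ref{Thm:main}. Two formal lemmas are kept for the appendix.

\section{Quantum cohomology and its principal block}\label{Sec:qc}

\subsection{Conventions}
Let $\cX$ be an orbifold of dimension $n$, with coarse space $X$ and inertia stack $I\cX$. Put $H(\cX)=H^{\mathrm{ev}}(I\cX,\CC)$. A class in $H^{2k}$ of a component of age $a$ has degree $k+a$, and $\deg$ also denotes the grading operator. The pairing is $(a,b)=\int_{I\cX}a\cup\mathrm{inv}^*b$. Cohomology classes of $X$ act on $H(\cX)$ by pullback and cup product.

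Curve classes $d$ are taken in $H_2(X,\ZZ)$ modulo torsion. Gromov--Witten numbers have genus zero and are normalized as in \cite[Sections 6 and 8]{AGV}: the classes $\psi$ come from the coarse curve, and $\langle1,a,b\rangle_0=(a,b)$.

Choose a homogeneous basis $\phi_0=1,\phi_1,\dots,\phi_N$ of $H(\cX)$. Put $\tau=\sum_{i\geq1}t^i\phi_i$ and $\partial_i=\partial/\partial t^i$, and define
\[
\corr{a_1,\dots,a_k}=\sum_{d,m}\frac{Q^d}{m!}\langle a_1,\dots,a_k,\underbrace{\tau,\dots,\tau}_m\rangle_d,
\qquad (a\star b,c)=\corr{a,b,c}.
\]
Let $R_\cX$ be the ring of sums $\sum_dQ^df_d$ over effective classes $d$, where $f_d$ is a power series in the $t^i$ with $\deg\phi_i\leq1$, whose coefficients are polynomials in the other $t^i$. By the dimension formula, $R_\cX$ contains the structure constants of $\star$. It is a domain, and we call its fraction field $\bbK_\cX$.

\subsection{The quantum connection}
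Put $E=c_1(\cX)+\sum_{i\geq1}(1-\deg\phi_i)t^i\phi_i$, and define operators by
\[
D_i=z\partial_i+\phi_i\star,\qquad \nabla=z\partial_z+\deg-z^{-1}E\star,\qquad
(Sa,b)=(a,b)+\corr{a,\frac b{z-\psi}}.
\]
The following identities are standard consequences of the dimension formula and of the string, divisor and topological recursion equations; see \cite{Ts} and \cite[Section 2]{I-integral}.
\begin{gather}
S\circ D_i=z\partial_i\circ S,\qquad S\circ\nabla=\bigl(z\partial_z+\deg-c_1(\cX)/z\bigr)\circ S,\label{Eq:S}\\
\bigl(S(-z)a,S(z)b\bigr)=(a,b),\label{Eq:unitary}\\
S(\tau+h)=e^{h/z}\,S(\tau)\big|_{Q^d\mapsto e^{h\cdot d}Q^d}\qquad\text{for }h\in H^2(X).\label{Eq:divisor}
\end{gather}
In particular $[D_i,D_j]=0$ and $[\nabla,D_i]=D_i$.

\subsection{The point class}
Let $\pt\in H^{2n}(X)$ be the class of a point.

\begin{lemma}\label{Lem:point}
Suppose that $X$ is not uniruled, and let $\pi\colon\cW\to X$ be a morphism from an orbifold. Then the operator $\Pi=\pi^*\pt\cup(-)$ on $H(\cW)$ commutes with $S$ and with quantum multiplication. An invariant with an insertion in the image of $\Pi$ vanishes unless $\pi_*d=0$. The same holds equivariantly for a torus acting on $\cW$ over $X$.
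\end{lemma}

\begin{proof}
Consider the maps $\pi\circ\mathrm{ev}_i$ from the stack of twisted stable maps of class $d$ to $X$. If $\pi_*d\neq0$, their images are closed and covered by rational curves. So they miss a point of $X$, and $\pt$ pulls back to zero. If $\pi_*d=0$, these maps all coincide. In both cases $\Pi$ can be moved from one insertion to any other.
\end{proof}

Take $\cW=\cX$. Then $\Pi a=\chi(a)\,\pt$, where $\chi(a)$ is the coefficient of $\phi_0$ in $a$. The lemma gives $a\star\pt=\chi(a)\,\pt$, so that
\[
\chi\colon\bigl(H(\cX)\otimes\bbK_\cX,\star\bigr)\longrightarrow\bbK_\cX
\]
is a homomorphism of algebras. We call the corresponding local factor \emph{principal}.

\subsection{Blocks}

\begin{definition}
A \emph{block} over a field $\bbK\supset\CC$ consists of
\begin{enumerate}
\item a free $\bbK[[z]]$-module $P$ of finite rank,
\item a $\bbK$-linear map $\nabla\colon P\to z^{-1}P$ with $\nabla(fv)=z\frac{df}{dz}v+f\nabla v$,
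\item a commutative subalgebra $A\subset\End(P/zP)$, and
\item an endomorphism $\Pi$ of $P$.
\end{enumerate}
An isomorphism of blocks is an isomorphism of modules which preserves $A$ and $\Pi$, and preserves $\nabla$ up to adding a scalar in $z^{-1}\bbK[[z]]$. Blocks over $\bbK_1$ and $\bbK_2$ are \emph{equivalent} if they become isomorphic after embedding $\bbK_1$ and $\bbK_2$, over $\CC$, in a common field.
\end{definition}

Equivalence is transitive, because two extensions of a field embed in a common extension.

\begin{definition}
Let $\cX$ be an orbifold whose coarse space is not uniruled. By Lemma \ref{Lem:splitting}, the principal factor lifts canonically to a summand $P_\cX$ of $H(\cX)\otimes\bbK_\cX[[z]]$ which is stable under the $D_i$, $\nabla$ and $\Pi$. Together with the algebra $A$ of quantum multiplications on $P_\cX/zP_\cX$, this is the \emph{principal block} $\fB(\cX)$.
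\end{definition}

\begin{lemma}\label{Lem:symplectic}
Let $X$ and $X'$ be symplectic deformation equivalent smooth projective varieties, with $X$ not uniruled. Then $X'$ is not uniruled, and $\fB(X)$ and $\fB(X')$ are equivalent.
\end{lemma}

\begin{proof}
The first statement is the theorem of Koll\'ar and Ruan. The diffeomorphism identifies the homology, the cohomology rings, $c_1$ and $\pt$. It also identifies the Gromov--Witten invariants, as the algebraic and symplectic ones agree \cite{LT,Si}. The structure constants therefore lie in the common subring of $R_X$ and $R_{X'}$ formed by the sums supported on classes effective for both. This subring is stable under the $\partial_i$. By the uniqueness in Lemma \ref{Lem:splitting}, both blocks come from one block over its fraction field.
\end{proof}

\section{The cobordism of a stacky blow-up}\label{Sec:cobordism}

\subsection{The construction}
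In this section and the next, $\cX$ is an orbifold whose coarse space $X$ is not uniruled. Let $\cZ\subset\cX$ be a connected smooth closed substack of codimension $c\geq1$. A \emph{stacky blow-up} $\widetilde\cX\to\cX$ is either the blow-up along $\cZ$, in which case we set $r=1$, or, when $c=1$, the $r$-th root stack along $\cZ$.

Let $u$ be the coordinate on $\PP^1$. Let $\cW$ be the stack-theoretic weighted blow-up of $\cX\times\PP^1$ along $\cZ\times\{0\}$ which gives weight $r$ to the ideal of $\cZ$ and weight $1$ to $u$. If $x_1,\dots,x_c$ are local equations of $\cZ$, then over $u\ne\infty$ the stack $\cW$ is locally the quotient of
\[
\{x_k=s^rx_k',\quad u=su',\quad(x',u')\neq0\}
\]
by $\gm$, acting on $(s,x',u')$ with weights $(-1,r,1)$. It is an orbifold, with a projection $\pi\colon\cW\to X$.

The torus $T=\gm$ acts on $\cW$ over $X$ by scaling $u$ and $u'$. Write $\lambda$ for the equivariant parameter. There are three fixed components,
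\[
F_0=\{u'=0\}=\widetilde\cX,\qquad\{s=x'=0\}=\cZ,\qquad F_\infty=\{u=\infty\}=\cX,
\]
and $T$ acts trivially on each of them as a stack. We call the divisors $F_0$ and $F_\infty$ the \emph{ends}.

For an end $F$, let $N$ be its normal bundle. Write $c_1^T(N)=w+\rho$, with $\rho\in H^2(F)$ and $w=\pm\lambda$. Let $\alpha\in[0,1)$ be the age of $N$, a locally constant function on $I F$. For $F_0$ we have $w=\lambda$. For $F_\infty$ we have $w=-\lambda$, $\rho=0$ and $\alpha=0$.

The rational $H^2$ of an end is spanned by classes from $X$ and the exceptional divisor, all of which extend to $\cW$. So curve classes of an end inject into those of $\cW$.

\subsection{Equivariant quantum cohomology}
The module $H_T^{\mathrm{ev}}(I\cW,\CC)$ is free over $\CC[\lambda]$, and its pairing is perfect. From now on the symbols $\phi_i$, $t^i$, $\tau$, $E$, $D_i$ and $S$ refer to the equivariant theory of $\cW$, with $\phi_0=1,\phi_1,\dots$ a homogeneous basis over $\CC[\lambda]$. Put
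\[
R=\CC[\lambda][[Q,t]],\qquad\bbK=\operatorname{Frac}R,\qquad
B=H_T^{\mathrm{ev}}(I\cW,\CC)\otimes_{\CC[\lambda]}\bbK .
\]
The stacks of twisted stable maps are proper, so the structure constants of the quantum product on $B$ lie in $R$.

Let $\res_F$ denote restriction to $IF$. By localization, the coefficient of a monomial in $Q$ and $t$ in $\res_FS$ is a rational function of $\lambda$ and $z$. As $\lambda$ has degree one, the operator $\nabla$ must be replaced by
\[
\nabla^0=z\partial_z+\lambda\partial_\lambda+\deg-z^{-1}E\star,
\]
where $\partial_\lambda$ and $\deg$ are computed in the basis $\phi_i$. We still have $[\nabla^0,D_i]=D_i$. For an end $F$, the second identity in \eqref{Eq:S} becomes
\begin{equation}\label{Eq:homogeneity}
\res_FS\circ\nabla^0=\Bigl(z\partial_z+\lambda\partial_\lambda+\deg_F+\alpha-\frac{c_1(F)+\rho+w}z\Bigr)\circ\res_FS .
\end{equation}
Here $\deg_F$ is the grading of $H(F)$, and $\alpha$ is the difference between the ages in $\cW$ and in $F$.

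\subsection{The general orbit}
Let $j\colon\ell=\PP^1\to\cW$ be a general fibre of $\pi$. The operator of Lemma \ref{Lem:point} is $\Pi=j_*j^*$. It is $B$-linear, so its kernel is an ideal of $B$.

\begin{proposition}\label{Prop:field}
The algebra $\bbK'=B/\ker\Pi$ is a field, of degree two over $\bbK$.
\end{proposition}

\begin{proof}
The module $H_T^*(\ell)$ has basis $1$ and $p=j^*[F_0]$, so $j^*$ is surjective. Restricting to the two ends shows that $j_*$ is injective. Hence $j^*$ identifies $\bbK'$ with $H_T^*(\ell)\otimes\bbK$ as a vector space.

By Lemma \ref{Lem:point}, only curves contracted by $\pi$ contribute to $\corr{a,b,\Pi c}$. Over a dense open $U\subset X$ we have $\cW=U\times\PP^1$, so this series equals the series $\corr{j^*a,j^*b,j^*c}$ of $\PP^1$ at the parameter $j^*\tau$. Thus $\bbK'$ is the equivariant quantum cohomology of $\PP^1$:
\[
\bbK'=\bbK[p]/(p^2-\lambda p-q),\qquad q=Q^\ell\exp\Bigl(\int_\ell\tau\Bigr).
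\]

It remains to show that $\lambda^2+4q$ is not a square in $\bbK$. Take an ample class $\omega$. Give $Q^d$ the weight $\omega\cdot d$, give $\lambda$ the weight $\frac12\omega\cdot\ell$, and give each $t^i$ the weight $1$. A nonzero element of $R$ has an initial form of lowest weight, which is a polynomial, and initial forms are multiplicative. The initial form of $\lambda^2+4q$ is $\lambda^2+4Q^\ell$. An equation $(\lambda^2+4q)f_1^2=f_2^2$ with $f_1,f_2\in R$ nonzero would make $\lambda^2+4Q^\ell$ the square of a rational function in $\lambda$, $Q$ and $t$. This is impossible, since as a polynomial in $\lambda$ it has simple roots.
\end{proof}

The derivations $\partial_i$ and $\partial_\lambda$ extend uniquely to $\bbK'$. The quotient map gives a character $B\otimes_\bbK\bbK'\to\bbK'$, and hence a local factor of $B\otimes_\bbK\bbK'$. Let
\[
P_\cW\subset(B\otimes_\bbK\bbK')[[z]]
\]
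be its lift, given by Lemma \ref{Lem:splitting}. It is stable under the $D_i$, $\nabla^0$ and $\Pi$. It is not yet a block, because $\nabla^0$ differentiates in $\lambda$. To correct this we need a connection in the direction of $\lambda$, which will be the logarithm of a shift operator.

\subsection{The shift operator}
Let $\sigma$ be the substitution $\lambda\mapsto\lambda-z$. For manifolds the next result is in \cite{BMO} and \cite{I-shift}. We repeat the construction in order to account for the twisted sectors.

\begin{proposition}\label{Prop:shift}
There is a $\sigma$-semilinear endomorphism $\bbS$ of $B[[z]]$ which commutes with the $D_i$ and satisfies
\begin{equation}\label{Eq:shift}
\res_FS\circ\bbS=Q^{d_F}C_F\,\sigma\circ\res_FS
\end{equation}
for every fixed component $F$. Here $d_F$ is a difference of effective classes and $C_F$ is independent of $Q$ and $t$. At the ends,
\[
C_{F_0}=\lambda+\rho-\alpha z,\qquad C_{F_\infty}=(z-\lambda)^{-1}.
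\]
\end{proposition}

\begin{proof}
Let a torus with equivariant parameters $\lambda$ and $z$ act on a new copy of $\PP^1$, with tangent weight $-z$ at $0$. Let it act on $\cO(-1)$ with weights $\lambda$ at $0$ and $\lambda-z$ at $\infty$. Let $\widehat\cW\to\PP^1$ be the associated bundle with fibre $\cW$, and let $\iota_0,\iota_\infty$ be the inclusions of the two special fibres. Pulling $\tau$ back along $\widehat\cW\to[\cW/T]$ gives a class $\hat\tau$ which restricts to $\tau$ over $0$ and to $\sigma\tau$ over $\infty$.

A point of a fixed component $F$ determines a section class $\beta_F$. Two such classes differ by a combination of orbit closures in the fibre. Put $d_F=\beta_F-\beta_{F_0}$, and define $\bbS$ on the basis by
\[
(\bbS\phi_i,\phi_k)=\sum_{\beta,m}\frac{Q^{\beta-\beta_{F_0}}}{m!}
\bigl\langle\iota_{0*}\phi_k,\ \iota_{\infty*}\sigma\phi_i,\ \hat\tau,\dots,\hat\tau\bigr\rangle^{\widehat\cW}_\beta ,
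\]
where $\beta$ runs over the classes of degree one over $\PP^1$ and $\hat\tau$ occurs $m$ times. By properness each invariant lies in $\CC[\lambda,z]$.

We compute by virtual localization \cite{GP}. A fixed map has one horizontal component, whose coarse image is a constant section in some $F\times\PP^1$. The rest of the curve lies over $0$ and $\infty$. So only classes $\beta_F+d$ with $d$ effective contribute, and the matrix of $\bbS$ has entries in $\bbK[[z]]$.

The horizontal component has inverse monodromies at $0$ and $\infty$, and no other stacky points. Such components are parametrized by $IF$. The summands of $T_F$ with nontrivial monodromy have no cohomology on them. Moving the two special points along $\PP^1$ contributes the weights $-z$ and $z$, which are cancelled by the Euler classes in $\iota_{0*}$ and $\iota_{\infty*}$. Smoothing a node of index $m_0$ over $0$ or $\infty$ has weight $(-z-\psi)/m_0$ or $(z-\psi)/m_0$. The resulting factor $m_0$ is the one which converts gluing over the rigidified inertia stack into the pairing on $IF$; see \cite[Sections 5 and 6]{AGV}. Summing over the curves above $0$ and $\infty$, we get
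\[
(\bbS\phi_i,\phi_k)=\sum_FQ^{d_F}\Bigl(C_F\,\sigma\bigl(\res_FS(z)\phi_i\bigr),\ \res_FS(-z)\phi_k\Bigr)_F .
\]
Here $(\ ,\ )_F$ is the contribution of $F$ to the equivariant pairing, and
\[
C_F=e_T(N_{IF/I\cW})\,\frac{e(H^1)}{e(H^0)},
\]
where $H^0$ and $H^1$ are the cohomology groups of the normal bundle of $F\times\PP^1$ on the horizontal component. By \eqref{Eq:unitary} this proves \eqref{Eq:shift}. It follows from \eqref{Eq:S} that $\bbS$ commutes with the $D_i$.

For $F_\infty$ the normal bundle is $\cO(1)$, with sections of weights $-\lambda$ and $z-\lambda$, and $e_T(N_{IF/I\cW})=-\lambda$. This gives $C_{F_\infty}$.

For $F_0$ put $x=\lambda+\rho$. The normal bundle has degree $-1$, with weights $x$ at $0$ and $x-z$ at $\infty$. If $\alpha=0$ it has no cohomology, and $C_{F_0}=x$. If $\alpha>0$, then $N_{IF/I\cW}=0$, and the bundle has age $\alpha$ at $\infty$ and $1-\alpha$ at $0$. Its local sections have the weights $x+(1-\alpha+k)z$ near $0$ and $x-(1+\alpha+k)z$ near $\infty$, for $k\geq0$. So $H^0=0$, and $H^1$ has the single missing weight $x-\alpha z$.
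\end{proof}

By Lemma \ref{Lem:splitting}, $\bbS$ preserves $P_\cW$.

\section{The two ends of the cobordism}\label{Sec:ends}

\subsection{Quantum Riemann--Roch}
Fix an end $F$. Its non-equivariant operators will be written $S_F$ and $\nabla_F$, and its homogeneous basis $\gamma_0=1,\gamma_1,\dots$. For a sufficiently divisible integer $b$, put
\begin{gather*}
\mathbf k=\CC((w^{-1/b}))[\log w],\qquad\cR=\mathbf k[[Q,t]],\qquad\bbL=\operatorname{Frac}\cR,\\
\cH=H(F)\otimes\mathbf k((z))[[Q,t]].
\end{gather*}
The variables $Q$ and $t$ are those of $\cW$, so $\bbK\subset\bbL$. Let $\fm\subset\cR$ be the ideal of series without constant term. Rational functions of $\lambda$ and $z$ will be expanded at $z=0$. Then $\sigma$ becomes $e^{-z\partial_\lambda}$.

Put $g(x)=-\int_0^x\log(w+y)\,dy$. With $B_m$ the Bernoulli polynomials, let $\Delta$ be multiplication on $\cH$ by
\[
\exp\Bigl(\sum_{m\geq0}\frac{B_m(\alpha)}{m!}\,(-z)^{m-1}g^{(m)}(\rho)\Bigr).
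\]
It is the product of $e^{-g(\rho)/z}$ and an invertible power series in $z$.

We shall evaluate the quantum cohomology of $F$ at points $\varsigma\in H(F)\otimes\cR$ with $\varsigma\equiv g(\rho)$ modulo $\fm$. Write
\[
\varsigma=\varsigma^0-\rho\log w+\sum_{k\geq1}\varsigma^k\gamma_k .
\]
Then $\varsigma^k\in\fm$ unless $\deg\gamma_k>1$. So there is a homomorphism $\iota\colon R_F\to\cR$ which sends $Q^d$ to $w^{-\rho\cdot d}Q^d$ and the $k$-th coordinate to $\varsigma^k$. In accordance with \eqref{Eq:divisor}, the product at $\varsigma$ is defined by base change along $\iota$, and
\[
S_F(\varsigma)=e^{\varsigma^0/z}S',\qquad S'=w^{-\rho/z}\,\iota(S_F).
\]

Let $\langle\cdots\rangle^{\mathrm{tw}}$ denote the invariants of $F$ twisted by the inverse equivariant Euler class of $N$, and let $\gamma^k$ be the dual basis for the twisted pairing $(\ ,\ )_F$. We use the genus zero quantum Riemann--Roch theorem of Coates and Givental \cite{CG} and Tseng \cite{Ts}, combined with Givental's description of the ruling of the Lagrangian cone \cite{Gi}. Both are stated for orbifolds in \cite[Theorem 4.1 and Appendix B]{CCIT}, with the opposite sign of $z$.

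\begin{theorem}\label{Thm:QRR}
Let $\mathbf u(z)\in H(F)\otimes\fm[[z]]$, and put
\begin{equation}\label{Eq:cone}
\mathbf f=z+\mathbf u(z)+\sum_{d,m,k}\frac{Q^d}{m!}
\Bigl\langle\underbrace{\mathbf u(-\psi),\dots,\mathbf u(-\psi)}_m,\frac{\gamma_k}{z-\psi}\Bigr\rangle^{\mathrm{tw}}_d\gamma^k .
\end{equation}
Then $\mathbf f=z\,\Delta\,S_F(\varsigma)\,v$ for some $\varsigma$ as above and some $v\in H(F)\otimes\cR[[z]]$.
\end{theorem}

In the references the characteristic class is $\exp\sum s_k\mathrm{ch}_k$, with formal variables $s_k$. We have specialized to $s_k=g^{(k+1)}(0)$, as is done in \cite{I-blowup}. This is legitimate: the effect of $s_0$ is explicit by the divisor equation, and by homogeneity each coefficient is polynomial in $s_1,s_2,\dots$.

\begin{lemma}\label{Lem:Delta}
The following hold on $\cH$.
\begin{enumerate}
\item $\Delta^{-1}(z\partial_z+\lambda\partial_\lambda+\deg_F+\alpha)\Delta=z\partial_z+\lambda\partial_\lambda+\deg_F+\rho/z+\frac12$.
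\item $\Delta^{-1}\circ C_F\,\sigma\circ\Delta=c_0\,\sigma$ for a unit $c_0\in\mathbf k[[z]]$.
\end{enumerate}
\end{lemma}

\begin{proof}
The series $\log\Delta$ is the sum of $(\rho/z+\frac12-\alpha)\log w$ and a series which is homogeneous of degree zero in $w$, $\rho$ and $z$. This gives (1).

For $F_\infty$ both $\Delta$ and $C_F$ are scalar units, so (2) is clear. For $F_0$, put $G(x)=x-x\log x$ and $x=\lambda+\rho$. The generating function of the Bernoulli polynomials gives
\[
\log\Delta=\frac{G(\lambda)}z+\frac{\partial_x\,e^{-\alpha z\partial_x}}{e^{-z\partial_x}-1}\,G(x).
\]
Hence
\[
\sigma(\log\Delta)-\log\Delta=\frac{G(\lambda-z)-G(\lambda)}z-\log(x-\alpha z).
\]
The first term is a scalar of the form $\log\lambda+O(z)$, and the second is $-\log C_{F_0}$.
\end{proof}

\subsection{Localization at an end}
The following argument goes back to Givental; compare \cite{Br} and \cite{FL}.

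\begin{lemma}\label{Lem:localization}
The expansion at $z=0$ of $\res_F(zS1)$ has the form \eqref{Eq:cone}.
\end{lemma}

\begin{proof}
By the string equation, $zS1=z+\tau+\sum_k\corr{\phi_k/(z-\psi)}\phi^k$, where $\phi^k$ is the dual basis. Compute its restriction to $IF$ by virtual localization. The fixed maps which contribute send the distinguished marking into $F$. Let $\Gamma$ be the connected component of the preimage of $F$ containing this marking.

If $\Gamma$ is a point, the marking lies on a component covering an orbit closure. Then $\psi$ is a nonzero multiple of $\lambda$ plus a nilpotent class, so the contribution is regular at $z=0$. Let $\mathbf u(z)$ be the sum of $\res_F\tau$ and all these contributions. It lies in $H(F)\otimes\fm[[z]]$.

Otherwise $\Gamma$ is a twisted stable map to $F$. Each of its other special points is either a marking carrying $\tau$, or a node at which a fixed map of the first kind is attached. The normal directions along $\Gamma$ produce the twisting class. Smoothing a node of index $m_0$ has the nonzero weight $(-\psi-\psi')/m_0$, where $\psi$ belongs to $\Gamma$ and $\psi'$ to the other branch. As in Proposition \ref{Prop:shift}, the factor $m_0$ is absorbed by the gluing. So the sum over all possibilities at one special point is the insertion $\mathbf u(-\psi)$, and these fixed maps give the last term of \eqref{Eq:cone}.
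\end{proof}

We can therefore write $\res_FS1=\Delta S_F(\varsigma)v$. Put $D_i^F=z\partial_i+(\partial_i\varsigma)\star$. Define an $\cR[[z]]$-linear map $\Psi$ from $\bigoplus_i\cR[[z]]\,\phi_i$ to $H(F)\otimes\cR[[z]]$ by $\Psi1=v$ and $\Psi\phi_i=D_i^Fv$ for $i\geq1$. Differentiating, we find
\begin{equation}\label{Eq:Psi}
\res_FS=\Delta\,S_F(\varsigma)\,\Psi,\qquad\Psi D_i=D_i^F\Psi,\qquad\Psi\Pi=\Pi\Psi .
\end{equation}
The last identity uses Lemma \ref{Lem:point} for $\cW$ and for $F$. Note that $\pi^*\pt$ restricts to the point class of $F$.

\subsection{Comparison of the summands}

\begin{proposition}\label{Prop:summands}
The homomorphism $\iota$ is injective, and so embeds $\bbK_F$ in $\bbL$. There is a $\bbK$-embedding $\bbK'\to\bbL$ such that $\Psi$ restricts to an isomorphism
\[
P_\cW\otimes_{\bbK'[[z]]}\bbL[[z]]\ \simeq\ P_F\otimes_{\bbK_F[[z]]}\bbL[[z]].
\]
Modulo $z$, it identifies the two algebras of quantum multiplications.
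\end{proposition}

\begin{proof}
Write $B_\cR$ for the quantum cohomology of $\cW$ over $\cR$, and $B_F$ for that of $F$ at $\varsigma$. Let $h\colon B_\cR\to B_F$ be the linear map with $h(1)=1$ and $h(\phi_i)=\partial_i\varsigma$. A bar will denote reduction modulo $z$.

{\sc Step 1: $h$ is the projection onto a direct factor.}
Modulo $\fm$ we have $S=1$. We also have $S_F(\varsigma)=e^{g(\rho)/z}$ there, since in degree zero an untwisted class acts by cup product. So modulo $\fm$ the map $\Psi$ is $\res_F$ followed by an invertible power series in $z$. As $\lambda$ is invertible in $\mathbf k$, the localization theorem shows that $\Psi$ is surjective modulo $\fm$. By completeness it is surjective.

By \eqref{Eq:Psi}, $\bar\Psi(a\star a')=h(a)\star\bar\Psi(a')$, and in particular $\bar\Psi(a)=h(a)\star\bar v$. Hence $\bar v$ is a unit, and $h$ is a surjective homomorphism of algebras.

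Modulo $\fm$, the algebra $B_\cR$ is a product indexed by the fixed components, and $\ker h$ is the product of the factors other than $F$. Lift the idempotent of $F$ to an idempotent $\epsilon\in B_\cR$. Then $h(\epsilon)$ is an idempotent congruent to $1$, so it equals $1$. Thus $h\colon\epsilon B_\cR\to B_F$ is a surjection of projective modules of equal rank, and so an isomorphism.

{\sc Step 2: $\iota$ is injective.}
Since $h$ is surjective modulo $\fm$, the functions $\varsigma^k|_{Q=0}$ with $k\geq1$ have independent differentials at $t=0$. Let $f=\sum Q^df_d$ be a nonzero element of $R_F$. Choose $d$ with $f_d\neq0$ and of least degree with respect to an ample class on $\cW$. The coefficient of $Q^d$ in $\iota(f)$ is $w^{-\rho\cdot d}f_d(\varsigma^k|_{Q=0})$. It is obtained from $f_d$ by translating the polynomial variables and pulling back along a formal submersion. So it is not zero.

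{\sc Step 3: the summands correspond.}
Extend scalars to $\bbL$, and let $\chi$ be the principal character of $B_F$. Suppose that $a\in B$ and $\Pi a=0$. Then $\Pi\circ(a\star)=0$. As $\bar\Psi$ is surjective, the operator $\Pi\circ(h(a)\star)=\chi(h(a))\Pi$ vanishes on $B_F$, and so $\chi(h(a))=0$. Thus $\chi\circ h$ factors through $\bbK'$. By Proposition \ref{Prop:field} it is an embedding of fields $\bbK'\to\bbL$ over $\bbK$. It commutes with the derivations, since $\bbK'$ is algebraic over $\bbK$.

For this embedding, $P_\cW\otimes\bbL[[z]]$ is the summand that Lemma \ref{Lem:splitting} attaches to the operators $D_i$ and the character $\chi\circ h$. By the chain rule, $P_F\otimes\bbL[[z]]$ and its complement are stable under the $D_i^F$. As $h$ is surjective, $P_F\otimes\bbL[[z]]$ is the summand attached to the $D_i^F$ and the same character. By that lemma, $\Psi$ maps the first summand to the second. By Step 1 this map is bijective modulo $z$, hence bijective, and it identifies the algebras.
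\end{proof}

\subsection{Comparison of the connections}
Identify the two summands by $\Psi$, and call the result $P$. Put
\[
D=S'^{-1}\circ z\partial_\lambda\circ S'=z\partial_\lambda+\partial_\lambda(\varsigma-\varsigma^0)\star .
\]
The operator $D+\partial_\lambda\varsigma^0$ commutes with the $D_i^F$, so $D$ preserves $P$. It is nilpotent on $P/zP$, because $\chi$ kills $\partial_\lambda(\varsigma-\varsigma^0)$.

\begin{lemma}\label{Lem:operators}
On $P$ we have
\begin{enumerate}
\item $\nabla^0=\nabla_F+\lambda z^{-1}D+a$ for a scalar $a\in z^{-1}\bbL[[z]]$, and
\item $\bbS=c\,e^{-D}$ for a unit $c\in\bbL[[z]]$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{Eq:homogeneity} and Lemma \ref{Lem:Delta}(1), the map $\Delta^{-1}\res_FS$ carries $\nabla^0$ to
\[
\bigl(z\partial_z+\deg_F-c_1(F)/z\bigr)+\lambda\partial_\lambda+\tfrac12-w/z .
\]
Conjugation by $e^{\varsigma^0/z}$ only adds a scalar. Conjugation by $S'$ turns the bracket into $\nabla_F$, by \eqref{Eq:S}, and turns $\lambda\partial_\lambda$ into $\lambda z^{-1}D$. With \eqref{Eq:Psi}, this proves (1).

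In the same way, \eqref{Eq:shift} and Lemma \ref{Lem:Delta}(2) give $\Psi\bbS=c\,U\Psi$, where
\[
U=S'^{-1}\circ\sigma\circ S',\qquad c=Q^{d_F}c_0\exp\bigl((\sigma\varsigma^0-\varsigma^0)/z\bigr).
\]
Taylor's formula gives $U=\sum_m(-D)^m/m!$ on $H(F)\otimes\cR[[z]]$. Here the coefficient of each monomial in $Q$ and $t$ converges $z$-adically.

We must check that this identity survives the passage to $\bbL$. Fix $k$. An element of $P/z^kP$ is a $\bbL$-multiple of one represented by some $y\in H(F)\otimes\cR[[z]]$. For large $m$ we have $D^my\equiv0$ modulo $z^k$, so $Uy\equiv e^{-D}y$ modulo $z^k$. Both $U$ and $e^{-D}$ are $\sigma$-semilinear, so they agree on $P$.
\end{proof}

\begin{proposition}\label{Prop:blowup}
The blocks $\fB(\widetilde\cX)$ and $\fB(\cX)$ are equivalent.
\end{proposition}

\begin{proof}
Modulo $z$, the operator $\bbS$ is $B$-linear, so it is multiplication by an element of $B$. On $P_\cW/zP_\cW$ it therefore has a single eigenvalue $\xi\in\bbK'$. By Lemma \ref{Lem:operators}(2), $\xi\neq0$. Using Lemma \ref{Lem:log}, define operators on $P_\cW$ by
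\[
D_\lambda=-\log(\xi^{-1}\bbS),\qquad\nabla_\cW=\nabla^0-\lambda z^{-1}D_\lambda .
\]
The derivatives in $\lambda$ cancel in $\nabla_\cW$. So $P_\cW$, with $\nabla_\cW$, the quantum multiplications and $\Pi$, is a block over $\bbK'$. Its definition does not involve the choice of an end.

Now fix an end $F$ and extend scalars to $\bbL$. By Lemmas \ref{Lem:operators}(2) and \ref{Lem:log}, the difference $D_\lambda-D$ is a scalar in $\bbL[[z]]$. By Lemma \ref{Lem:operators}(1), the difference $\nabla_\cW-\nabla_F$ is then a scalar in $z^{-1}\bbL[[z]]$. Together with \eqref{Eq:Psi} and Proposition \ref{Prop:summands}, this shows that our block is equivalent to $\fB(F)$. Apply this to $F_0=\widetilde\cX$ and to $F_\infty=\cX$.
\end{proof}

\subsection{Birational invariance}

\begin{proof}[Proof of Theorem \ref{Thm:birational}]
We use the destackification theorem of Bergh and Rydh \cite{Be,BR}. It says that for an orbifold $\cX$ there is a sequence of stacky blow-ups $\cX_m\to\dots\to\cX$ such that the coarse space $X_m$ is smooth, and $\cX_m$ is obtained from $X_m$ by taking roots of the components of a simple normal crossings divisor. In particular $\cX_m\to X_m$ is also a sequence of stacky blow-ups. Stacky blow-ups preserve projectivity of the coarse space. By Proposition \ref{Prop:blowup}, $\fB(\cX)$ is equivalent to $\fB(X_m)$.

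We may thus assume that $\cX$ and $\cX'$ are smooth projective varieties. By weak factorization \cite{AKMW}, they are joined by blow-ups and blow-downs of smooth projective varieties along smooth centres. Apply Proposition \ref{Prop:blowup} again.
\end{proof}

\section{The age grading of a minimal orbifold}\label{Sec:age}

\subsection{The leading part of the quantum product}
Let $\cY$ be a minimal orbifold of dimension $n$, and put $H=H(\cY)$. Let $\phi_i$ again denote a homogeneous basis of $H$. For homogeneous $a$ and $b$, the coefficient of $Q^dt^{i_1}\cdots t^{i_m}$ in $a\star b$ has degree
\begin{equation}\label{Eq:degree}
\deg a+\deg b+K_\cY\cdot d+\sum_k(\deg\phi_{i_k}-1).
\end{equation}
Minimality says that $K_\cY\cdot d\geq0$ and that $\deg\phi_i\geq1$ for $i\geq1$. So $\star$ respects the decreasing filtration by degree. Let $G_\cY$ be the associated graded algebra over $\bbK_\cY$.

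\begin{lemma}\label{Lem:minimal}\hfill
\begin{enumerate}
\item We have $P_\cY=H\otimes\bbK_\cY[[z]]$.
\item The operator $-E\star$ is the sum of cup product with $K_\cY$ and of operators of degree greater than one.
\item If $K_\cY$ is ample and all twisted sectors have age greater than one, then $G_\cY$ is the Chen--Ruan ring $H\otimes\bbK_\cY$.
\end{enumerate}
\end{lemma}

\begin{proof}
Classes of positive degree are nilpotent, so the quantum ring is local. This is (1).

The class $E+K_\cY$ has only components of degree greater than one. By the divisor equation, the correction to cup product with $K_\cY$ in class $d$ carries the factor $K_\cY\cdot d$. So it vanishes unless $K_\cY\cdot d>0$, and (2) follows from \eqref{Eq:degree}.

In case (3), a term contributing to $G_\cY$ has $d=0$, and all the $\phi_{i_k}$ are untwisted divisor classes. The divisor equation then forces $m=0$.
\end{proof}

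\subsection{The grading is intrinsic}
Extend scalars to a field $\Omega\supset\bbK_\cY$, and consider the algebra $\End(H)\otimes\Omega((z))$ with its derivation $\delta=[\nabla,-]$. This derivation does not change when a scalar is added to $\nabla$.

For $a\in\QQ$, let $V^a$ be the $\Omega[[z]]$-span of the elements $z^k\varphi$ with $\varphi$ homogeneous and $k+\deg\varphi\geq a$. This is a discrete, exhaustive, decreasing filtration by lattices, with $zV^a=V^{a+1}$. By Lemma \ref{Lem:minimal}(2), $\delta$ preserves it, and
\begin{equation}\label{Eq:graded}
\delta-a=z^{-1}[K_\cY,-]\qquad\text{on }\gr_V^a .
\end{equation}
The right hand side is nilpotent.

These properties characterize $V$, by the usual argument for the Kashiwara--Malgrange filtration. Indeed, let $V'$ be a second such filtration. On $\gr_V^a\gr_{V'}^{a'}$ both $\delta-a$ and $\delta-a'$ are nilpotent, so this space vanishes for $a\neq a'$. Since any two lattices are commensurable, it follows that $V=V'$.

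\begin{proof}[Proof of Theorem \ref{Thm:main}]
By Theorem \ref{Thm:birational} and Lemma \ref{Lem:symplectic}, applied along the chain, $\fB(\cY)$ and $\fB(\cY')$ become isomorphic over some field $\Omega$. Put $H'=H(\cY')$. By Lemma \ref{Lem:minimal}(1), conjugation by the isomorphism is an isomorphism of algebras
\[
\End(H)\otimes\Omega[[z]]\simeq\End(H')\otimes\Omega[[z]].
\]
It commutes with $\delta$, so it preserves $V$. Passing to associated graded algebras gives a graded isomorphism
\[
\Phi\colon\End(H)\otimes\Omega[z]\simeq\End(H')\otimes\Omega[z]
\]
of $\Omega[z]$-algebras. The operator $\Pi$ is homogeneous and is part of the block, so $\Phi(\Pi)=\Pi$. By \eqref{Eq:graded}, $\Phi(K_\cY)-K_{\cY'}$ is central of degree one, and so a multiple of $z$.

Reducing modulo $z$, we get a graded isomorphism $\bar\Phi\colon\End(H)\otimes\Omega\simeq\End(H')\otimes\Omega$ with
\[
\bar\Phi(K_\cY)=K_{\cY'},\qquad\bar\Phi(\Pi)=\Pi .
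\]
As an operator on $H$, the power $K_\cY^j$ is nonzero exactly when $j\leq\nu(X)$. Moreover $K_\cY^n=\vol(X)\,\Pi$, with $\Pi\neq0$. The same holds for $\cY'$, and (1) follows.

The map $\bar\Phi$ is also the associated graded, for the filtrations by degree, of the isomorphism $\End(H)\otimes\Omega\simeq\End(H')\otimes\Omega$ obtained by setting $z=0$ at the start. That isomorphism identifies the algebras of quantum multiplications. The lowest degree occurring in the operator $a\star$ is the lowest degree occurring in $a$, as one sees by applying it to $1$. So the associated graded algebras of these subalgebras are $G_\cY\otimes\Omega$ and $G_{\cY'}\otimes\Omega$, acting on themselves, and $\bar\Phi$ identifies them. This proves (2).

In case (3), Lemma \ref{Lem:minimal}(3) now gives an isomorphism of the required kind over $\Omega$. Such isomorphisms form a scheme of finite type over $\CC$. It has an $\Omega$-point, and so it has a $\CC$-point.
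\end{proof}

\section{Two examples}

\subsection{Kummer varieties}
Let $A$ be an abelian variety of dimension $n\geq3$. The orbifold $\cY=[A/\pm1]$ is minimal, with $4^n$ twisted sectors of age $n/2$. Blowing up the singular points of its coarse space gives a manifold $X$, with exceptional divisors $E_i\simeq\PP^{n-1}$ of normal bundle $\cO(-2)$. We have
\[
K_X\equiv\Bigl(\frac n2-1\Bigr)\sum_iE_i,\qquad K_X^n=4^n\Bigl(\frac n2-1\Bigr)^n(-2)^{n-1}.
\]
For odd $n$ this number is positive, although $\kappa(X)=0$.

The even cohomology of $X$ has dimension $2^{2n-1}+(n-1)4^n$. By Theorem \ref{Thm:birational} its principal block has rank $2^{2n-1}+4^n$, and the operator \eqref{Eq:graded} vanishes on it. Thus the quantum product discards $n-2$ classes for each singular point and keeps one, which accounts for the twisted sector.

\subsection{A fractional volume}
A general hypersurface of degree $46$ in $\PP(4,5,6,7,23)$ has terminal quotient singularities, and ample canonical class $\cO(1)$ of volume $1/420$; see \cite{IF}. Let $X$ be any smooth projective model. The volume is not an integer, so $X$ has no smooth minimal model. Nevertheless the genus zero Gromov--Witten theory of the manifold $X$ determines the number $1/420$, and the even Chen--Ruan ring of the hypersurface.

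\appendix

\section{Two lemmas on formal connections}

Let $L$ be a field of characteristic zero. Derivations of $L$ act on $L[[z]]$ coefficientwise.

\subsection{Splitting}
The first lemma is a form of the classical splitting lemma for formal connections; compare \cite{HMT} and \cite{KKPY}.

\begin{lemma}\label{Lem:splitting}
Let $\partial_1,\dots,\partial_N$ be derivations of $L$. Let $M$ be a free $L[[z]]$-module of finite rank, with commuting additive operators $D_i$ such that $D_i(fv)=z\partial_i(f)v+fD_iv$. Let $\chi\in L^N$.
\begin{enumerate}
\item There is a unique decomposition $M=M_\chi\oplus M'$ into submodules stable under the $D_i$ such that $M_\chi/zM_\chi$ is the joint generalized $\chi$-eigenspace in $M/zM$.
\item A homomorphism of such modules which commutes with the $D_i$ respects the decompositions. This remains true for maps which are semilinear for an automorphism of $L[[z]]$ that fixes $z$ and is the identity modulo $z$.
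\item Let $\nabla$ be an operator on $M[z^{-1}]$ satisfying the Leibniz rule for some derivation of $L((z))$. If $[\nabla,D_i]=\epsilon D_i$ for all $i$, with $\epsilon\in\{0,1\}$, then $\nabla$ respects the decomposition.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D$ be a general $\QQ$-linear combination of the $D_i$. Modulo $z$, its spectrum on the generalized $\chi$-eigenspace is disjoint from its spectrum on the invariant complement. We can arrange this for two modules at once.

We use one observation. Suppose that a linear map, or a semilinear map as in (2), commutes with $D$, and that $D$ has disjoint spectra modulo $z$ on its source and target. Then the map is zero, since its term of lowest order in $z$ intertwines two $L$-linear operators with no common eigenvalue.

Write $D=z\partial+\sum_kC_kz^k$, with $C_0$ block diagonal. Conjugating by $1+z^kY$ leaves $C_0,\dots,C_{k-1}$ unchanged and adds $[C_0,Y]$ to $C_k$. The operator $[C_0,-]$ is bijective on off-diagonal matrices. So by induction we obtain a decomposition stable under $D$.

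The off-diagonal parts of $D_i$, and of an operator $\nabla$ as in (3), are linear and commute with $D$. By the observation they vanish. The observation also gives (2), and (2) applied to the identity gives uniqueness.
\end{proof}

\subsection{Logarithms}

\begin{lemma}\label{Lem:log}
Let $\partial$ be a derivation of $L$, and put $\sigma=e^{-z\partial}$. Let $U$ be a $\sigma$-semilinear endomorphism of a free $L[[z]]$-module of finite rank, which is unipotent modulo $z$.
\begin{enumerate}
\item The series $D=-\log U$ converges $z$-adically, and $D(fv)=z\partial(f)v+fDv$.
\item If $c\in1+zL[[z]]$, then $\log(cU)-\log U$ is a scalar in $L[[z]]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work modulo a fixed power of $z$. Then the additive operator $U-1$ is nilpotent. So $U^k=\sum_m\binom km(U-1)^m$ is a polynomial in the integer $k\geq0$, whose derivative at $k=0$ is $\log U$. The same applies to the operators $\sigma$ and $c\sigma$ on $L[[z]]$. Differentiating the identities
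\[
U^k(fv)=\sigma^k(f)\,U^kv,\qquad(cU)^k=\bigl((c\sigma)^k(1)\bigr)\,U^k
\]
at $k=0$ gives (1) and (2).
\end{proof}

\end{document}
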